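\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ov}{\overline}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\s}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Gluing pseudoholomorphic curves along ghosts, and the failure of sharp compactness in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For almost complex structures near the standard one on $\CP^n$, the closure of the space of smooth pseudoholomorphic curves of genus zero or one carries a fundamental class. It has long been hoped that this extends to all genera. We show that it fails for every $g\ge3$ and $n\ge3$, in all large degrees, for generic almost complex structures near the standard one. The closure has a boundary of real codimension one, consisting of stable maps with a constant component. The same happens, for suitable almost complex structures and classes of large Chern number, in general symplectic manifolds of dimension at least six. We deduce that counts of simple curves need not be invariants, even in classes which admit no multiple covers and no splitting. The proof uses obstruction bundle gluing. The boundary is created by a term in the obstruction section which involves the Nijenhuis tensor.
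\end{abstract}

\section{Introduction}

Hutchings and Taubes \cite{ht} counted the ends of a moduli space of pseudoholomorphic curves at which an obstructed branched cover of a cylinder appears. This paper applies their method when the obstructed component is a \emph{ghost}, that is, a constant map from a curve of positive genus.

\subsection{Geometric setup}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge6$. Let $\mc J$ be the space of $\omega$-compatible, or else of $\omega$-tame, almost complex structures, with the $C^\infty$ topology. Given $A\in H_2(X;\mathbb Z)$, let $\mc M^*_{g,k}(A;J)$ be the space of simple $J$-holomorphic maps in the class $A$ whose domain is smooth, connected, of genus $g$, and has $k$ marked points. Call $J$ \emph{regular} if all of these maps are unobstructed. Generic $J$ are regular, and for such $J$ the moduli space is an oriented manifold of dimension
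\[
d=2\big(c_1(A)+(n-3)(1-g)+k\big).
\]

Let $\ov{\mc M}{}^*_{g,k}(A;J)$ be its closure in the space of stable maps. By a \emph{fundamental class} we mean a rational \v Cech homology class on the closure which restricts to the orientation class of $\mc M^*_{g,k}(A;J)$.

In positive genus, many stable maps with ghosts are not limits of smooth curves. It is an old problem to find a ``sharp'' compactification which omits them and is still good for counting curves; see \cite[\S1.1]{z1} and \cite[Question 1]{z2}. Zinger \cite{z1} solved this in genus one. In particular he proved that for all $J$ near the standard structure on $\CP^n$, the closure of the space of smooth curves has a fundamental class. Genus two is studied in \cite{wang,niu}.

In arbitrary genus, Doan--Walpuski \cite{dw} and Ekholm--Shende \cite{es1} proved that a ghost in a limit of smooth curves forces a singularity of the image. In dimension six this gives the invariance of counts of simple curves with incidence constraints in primitive classes \cite{dw}; see also \cite{z3}. Reduced invariants in higher genus have so far been defined by perturbing the equation, in \cite{es2} for Calabi--Yau threefolds and by Xu \cite{xu} in general.

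\subsection{Statement of the main results}

\begin{definition}
Let $3\le h\le n$. The pair $(A,g)$ is \emph{$h$-ample} if the following holds. The class $A$ is represented by a map from a closed oriented surface $S$, with components $S_a$ of genus $g_a$ and class $A_a$, and there are positive integers $r_a$ with sum $2h-2$, such that
\[
g=h+\sum_a(g_a+r_a-1),\qquad \omega(A_a)>0,\qquad c_1(A_a)\ge n(3r_a+g_a-1).
\]
\end{definition}

On $\CP^n$ this holds whenever $n,g\ge h$ and the degree is large. For another example, give both generators of $H_2(S^2\times\CP^{n-1})$ area $1$, and let $A=(1-j)[S^2]+j[\CP^1]$. If $n\ge h$, $g\ge3h-3$, and $j$ is large, then $(A,g)$ is $h$-ample with $S$ connected. Here $\omega(A)=1$, so every stable map in the class $A$ has exactly one nonconstant component, which is simple.

\begin{theorem}\label{thm:class}
If $(A,g)$ is $3$-ample, then there is a nonempty open set $U\subset\mc J$ such that for every regular $J\in U$ and every $k\ge0$, the space $\ov{\mc M}{}^*_{g,k}(A;J)$ has no fundamental class.

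If $X=\CP^n$ with $n\ge3$, if $g\ge3$, and if the degree is sufficiently large, then $U$ can be taken dense in a neighborhood of the standard complex structure.
\end{theorem}

The failure is local, and occurs at a point near which all smooth curves are simple. So it is not cured by including multiple covers.

To state the consequences for curve counting, let $\ov M{}^{\,\circ}_{g,k}$ be the manifold of stable curves without automorphisms. We impose constraints using one of the two maps
\[
\Psi=(\mathrm{domain},\ev)\quad\text{or}\quad\Psi=\ev,
\]
and we write $P=\ov M{}^{\,\circ}_{g,k}\times X^k$ or $P=X^k$ accordingly. A \emph{constraint} is a nonempty compact co-oriented submanifold $K\subset P$, without boundary, of codimension $d$. For generic $J$, the set $\Psi^{-1}(K)\cap\mc M^*_{g,k}(A;J)$ is an oriented $0$-manifold. When it is finite, let $\#(J,K)$ be its signed cardinality. We say that $K$ \emph{has an invariant count on} $\mc J'\subset\mc J$ if $\#(J,K)$ is defined and constant on some residual subset of $\mc J'$.

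\begin{theorem}\label{thm:mixed}
If $(A,g)$ is $3$-ample and $k$ is sufficiently large, then every constraint in $\ov M{}^{\,\circ}_{g,k}\times X^k$ is isotopic to one which has no invariant count on $\mc J$.
\end{theorem}

In high dimensions, the boundary is visible to the evaluation map alone.

\begin{theorem}\label{thm:primary}
Suppose that $(A,g)$ is $12$-ample and $k$ is sufficiently large.
\begin{description}
\item{(a)} For all regular $J$ in a nonempty open subset of $\mc J$, the limit set of $\ev:\mc M^*_{g,k}(A;J)\to X^k$ contains a submanifold of dimension $d-1$. In particular $\ev$ is not a pseudocycle. On $\CP^n$ in large degree, the open set can be taken dense near the standard complex structure.
\item{(b)} There are a tame $J_1$ and a closed Darboux ball $B\subset X$ such that every constraint in $X^k$ is isotopic to one which has no invariant count on $\mc J_B:=\{J\text{ tame}\mid J=J_1\text{ on }B\}$.
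\end{description}
\end{theorem}

\begin{remark}
Every nonconstant closed curve leaves $B$, so the usual transversality theorems for simple curves hold for generic $J\in\mc J_B$. However, we have not proved (b) with $\mc J$ in place of $\mc J_B$. Note also that our results concern the actual limits of smooth curves. They do not exclude virtual classes on larger spaces, and they are consistent with \cite{es2,xu}.
\end{remark}

\subsection{Guide to the paper}

In \S\ref{sec:setup} we define an obstruction section $\s$ whose zeroes are the smoothings of a ghost. In \S\ref{sec:asym} we expand $\s$ to second order. In \S\ref{sec:deform} we deform $\s$ to an explicit section $\s_0$, with no zeroes crossing the boundary of the domain, and so count ends of the moduli space. This scheme is taken from \cite{ht}, as is the principle that $\s_0$ pairs the cokernel with the asymptotic coefficients of the adjacent curves. In \S\ref{sec:exist} we construct the required stable maps and prove Theorem~\ref{thm:class}. Theorems~\ref{thm:mixed} and \ref{thm:primary} are proved in \S\ref{sec:wall} and \S\ref{sec:rigid}.

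Here is the mechanism. The first order term of $\s$ pairs the holomorphic $1$-forms on the ghost with the derivatives of the adjacent branches. This term is well known; see \cite{ionel,z1,niu,dw}. We attach the branches at the zeroes of a holomorphic $1$-form $\alpha_0$, so that the first order term for $\alpha_0$ vanishes. In genus three, this is a plane quartic shrinking into a quadruple point. If $\eps\in\C^*$ is the scale of the shrinking curve, then the equation belonging to $\alpha_0$ is essentially
\[
\eps^2w+\ov\eps^{\,2}\Theta=0.
\]
Here $w$ is a combination of second derivatives of the branches, and $\Theta$ is an integral of the Nijenhuis tensor over the ghost. If $J$ is integrable, then $w=0$, and the solutions form a punctured disc which is compactified by one point. If $\Theta\ne0$, then $w=-(\ov\eps/\eps)^2\Theta$ remembers the argument of $\eps$. The solutions now form a cylinder whose end wraps four times around a circle of stable maps.

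\section{The gluing construction}\label{sec:setup}

Fix $3\le h\le n$, and put $e=h-1$ and $r=2e$.

\subsection{Preliminaries}

\paragraph{(i)} Let $C$ be a non-hyperelliptic curve of genus $h$, and let $\alpha_0\in H^0(K_C)$ have simple zeroes $p_1,\dots,p_r$. Choose coordinates $y_i$ centered at $p_i$ on disjoint discs $|y_i|\le2$. Write a holomorphic $1$-form as
\[
\alpha=(\alpha(p_i)+\alpha'(p_i)y_i+\cdots)\,dy_i,
\]
and put $a_i=\alpha_0'(p_i)\ne0$. Order the points so that $p_1,\dots,p_e$ impose independent conditions on $H^0(K_C)$. By Riemann--Roch, so do $p_{e+1},\dots,p_r$. Choose $\alpha_1,\dots,\alpha_e$ with $\alpha_l(p_i)=\delta_{li}$ for $i\le e$, and put $f_l=\alpha_l/\alpha_0$. Then $f^{\rm can}=(f_1,\dots,f_e)$ is the affine part of the canonical embedding. Denote its principal part at $p_i$ by $c_i/y_i$, where $c_i\in\C^e$.

Given $v_1,\dots,v_r\in\C^n$ and $t\in\C^r$, consider the equations
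\begin{equation}\label{eq:first}
\sum_{i=1}^rt_i\,\alpha_l(p_i)\,v_i=0,\qquad l=1,\dots,e.
\end{equation}
They hold if and only if there is a meromorphic map $f$ to $\C^n$ with principal parts $t_iv_i/y_i$ and no other poles. Up to a constant, this map is then
\begin{equation}\label{eq:f}
f=\sum_{l=1}^et_la_lv_lf_l.
\end{equation}

\begin{lemma}\label{lem:noether}
Suppose that \eqref{eq:first} holds for $t=\mu\in(\C^*)^r$, and that $v_1,\dots,v_e$ are linearly independent, with span $V$. Then $v_{e+1},\dots,v_r$ is a basis of $V$, and every solution of \eqref{eq:first} is a multiple of $\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq:f}, an isomorphism $\C^e\to V$ sends $c_i$ to $\mu_iv_i$ for all $i$. This proves the first claim. It also turns \eqref{eq:first} into the statement that $\sum_it_i(\mu_ia_i)^{-1}\alpha(p_i)\tilde\alpha(p_i)=0$ for all $\alpha,\tilde\alpha\in H^0(K_C)$. By Max Noether's theorem, the products $\alpha\tilde\alpha$ span $H^0(K_C^2)$. The evaluation map $H^0(K_C^2)\to\C^r$ has kernel $\alpha_0H^0(K_C)$, and so has rank $2h-3=r-1$. Thus the solutions form a line.
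\end{proof}

\paragraph{(ii)} Let $S$ be a compact Riemann surface, possibly disconnected, with distinct points $q_1,\dots,q_r,z_1,\dots,z_k$. Assume that each component contains some $q_i$ and at least $r+2$ of the marked points $z_j$. Assume also that $(S,z_1,\dots,z_k)$ and $(C,p_1,\dots,p_r)$ have no automorphisms. Choose coordinates $x_i$ centered at $q_i$ on disjoint discs $|x_i|\le2$ which avoid the marked points.

Let $m\in\mc C$ and $s\in\mc S$ parametrize the universal deformations of $(C,p)$ and $(S,q,z)$. We realize these by varying the complex structures away from the coordinate discs, and away from one more disc in $C$. Joining the two surfaces by the necks $x_iy_i=t_i$ gives a curve $\Sigma_{m,s,t}$. If $g$ is its genus, then $(m,s,t)$ are local coordinates on $\ov M{}^{\,\circ}_{g,k}$.

Extend $\alpha_0,\dots,\alpha_e$ smoothly over $\mc C$, keeping their values at $p_1,\dots,p_e$ fixed. Put $b_i=\alpha_0(p_i)$ for $i>e$. Moving these points shows that $b:\mc C\to\C^e$ is a submersion. Its zero set $\mc C_0$ is the locus where $\sum p_i$ is canonical. We fix a local product decomposition $\mc C=\mc C_0\times\C^e$ whose second projection is $b$.

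\paragraph{(iii)} Near a point of $X$, fix vector fields which form a complex frame for all $J$ under consideration. Take a chart $Z=(Z_1,\dots,Z_n)$ centered at a nearby point $o$, in which $J$ and the frame are standard at $o$. The Cauchy--Riemann equation then reads $\dbar u+Q(u)\ov{\partial u}=0$, where $Q$ is a complex matrix with $Q(0)=0$. Write
\[
Q(Z)\ov\xi=B_1(Z,\ov\xi)+B_2(\ov Z,\ov\xi)+O(|Z|^2|\xi|)
\]
with $B_1,B_2$ complex bilinear. Replacing $Z$ by $Z+B_1(Z,\ov Z)+\frac12B_2(\ov Z,\ov Z)$ removes $B_1$ and the symmetric part of $B_2$. In the resulting \emph{adapted chart},
\begin{equation}\label{eq:N}
Q(Z)\ov\xi=N(\ov Z,\ov\xi)+O(|Z|^2|\xi|),
\end{equation}
where $N$ is complex bilinear and skew. Up to a constant factor, $N$ is the Nijenhuis tensor at $o$. Starting from affine changes of one fixed chart, we obtain adapted charts which depend smoothly on $o$ and analytically on the $1$-jet of $J$ at $o$.

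Let $u$ be $J$-holomorphic near $q_i$. Since $N$ is skew, $\dbar u=O(|x_i|^2)$ in the adapted chart centered at $u(q_i)$. Hence there are $v_i,w_i\in\C^n$ with
\begin{equation}\label{eq:taylor}
u=v_ix_i+w_ix_i^2+O(|x_i|^3).
\end{equation}

\paragraph{(iv)} For a $J$-holomorphic immersion $u:S\to X$, let $D$ be the linearized Cauchy--Riemann operator on $u^*TX$. Let $D^\perp$ be the induced operator on the normal bundle.

\begin{definition}
The immersion $u$ is \emph{good} if:
\begin{description}
\item{(G1)} $u(q_1)=\cdots=u(q_r)$, and $u$ is otherwise injective.
\item{(G2)} $D$ is surjective, and $(u(q_i),v_i,w_i)_{i=1}^r$ defines a submersion on the manifold of nearby $J$-holomorphic maps with the same domain.
\item{(G3)} No nonzero element of $\ker D^\perp$ vanishes at $k-1$ of the marked points.
\end{description}
\end{definition}

Let $\mc Y_J$ be the manifold of pairs $\mathbf u=(s,u)$ with $u$ good and $u(q_1)$ in the region of (iii). Conditions (G2) and (G3) are open, so $\mc Y_J$ locally varies smoothly with $J$. We regard a point of $\mc C\times\mc Y_J$ as a stable map on $\Sigma_{m,s,0}$ which is constant on $C$. Let $A$ be its homology class.

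\subsection{The obstruction section}

Choose an $h$-dimensional space of $(0,1)$-forms, supported in the extra disc in $C$, which pairs perfectly with $H^0(K_C)$. Let $E$ be its tensor product with $\C^n$. Using the frame, we view $\nu\in E$ as a $(0,1)$-form with values in $TX$. Let $\mc T_J$ be the space of solutions of
\begin{equation}\label{eq:thick}
\dbar_Ju=\nu,\qquad u:\Sigma_{m,s,t}\to X,\quad\nu\in E,
\end{equation}
with the Gromov topology. Define the \emph{obstruction section} on $\mc T_J$ by
\[
\s(\alpha)=-\frac1{2\pi i}\int_C\nu\wedge\alpha\in\C^n,\qquad\alpha\in H^0(K_C).
\]
Its zeroes are exactly the $J$-holomorphic maps.

\begin{proposition}\label{prop:glue}
Near any point of $\mc C\times\mc Y_J\times\{0\}$, there is a homeomorphism from $\mc C\times\mc Y_J\times\C^r$ onto an open subset of $\mc T_J$. It preserves $(m,s,t)$ and is the obvious inclusion where $t=0$. Where all $t_i\ne0$, the space $\mc T_J$ is cut out transversely.
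\end{proposition}

\begin{proof}
We use the unobstructed gluing theorem \cite[App.\ B]{pardon}, \cite{swami}. It says the following. If $(\xi,\nu)\mapsto D\xi-\nu$ is surjective at a solution on a fixed nodal curve, then surjectivity persists nearby, and the space of solutions is locally a topological product over the deformation space of the curve.

On $C$ our operator is $(\xi,\nu)\mapsto\dbar\xi-\nu$, which is onto, with kernel the constants. On $S$ it is onto with arbitrary values at the $q_i$, by (G2). So the theorem applies. By the implicit function theorem, the only nearby solutions on $C$ are the constants with $\nu=0$. Hence the locus $t=0$ in $\mc T_J$ is $\mc C\times\mc Y_J$, and we use it to parametrize the product.
\end{proof}

In particular $\mc T_J$ has dimension $d+2nh$. Where all $t_i\ne0$ it is oriented in the usual way, and for regular $J$ this induces the usual orientation of $\s^{-1}(0)$.

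\section{Asymptotics of the obstruction section}\label{sec:asym}

\subsection{The asymptotic formula}

Given $m\in\mc C_0$, $\mathbf u\in\mc Y_J$ and $\mu\in\C^r$, define $f$ by \eqref{eq:f} with $t=\mu$, and put
\begin{equation}\label{eq:Theta}
\Theta=-\frac1{2\pi i}\int_CN(\ov f,d\ov f)\wedge\alpha_0\in\C^n.
\end{equation}
Since $N$ is skew and $\alpha_0(p_i)=0$, the integrand is $O(|y_i|^{-1})$. So the integral converges absolutely and is smooth in the parameters. Stokes' theorem gives $\int_Cd\ov f_l\wedge\alpha_0=0$, so adding a constant to $f$ does not change $\Theta$.

Consider a sequence of solutions $(J,m,s,t,u,\nu)$ of \eqref{eq:thick}, with all $t_i\ne0$, which converges to a point of $\mc C\times\mc Y_{J_\infty}$. We suppress the index of the sequence and write $\rho=\max_i|t_i|$. The symbols $v_i,w_i,a_i,\Theta$ refer to the limit.

\begin{proposition}\label{prop:asym}
\begin{description}
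\item{(a)} For $l=0,\dots,e$ we have $\s(\alpha_l)=\sum_it_i\alpha_l(p_i)v_i+o(\rho)$.
\item{(b)} Suppose also that $t/t_1\to\mu\in(\C^*)^r$, that $b\to0$, and that $\s=o(\rho)$. Then with $\eps=t_1$,
\[
\s(\alpha_0)=\eps\sum_{i>e}b_i\mu_iv_i+\eps^2\sum_{i=1}^ra_i\mu_i^2w_i+\ov\eps^{\,2}\Theta+o(\rho|b|+\rho^2).
\]
\end{description}
\end{proposition}

These formulas are unchanged if all the $x_i$ are rescaled by one positive constant. So we may assume that $u$ has very small diameter and derivative on the necks $|x_i|,|y_i|\le2$, where we use the cylindrical metric.

Fix $p_*\in C$ outside the coordinate discs, and work in the adapted chart centered at $u(p_*)$. On the ghost and the necks, \eqref{eq:thick} becomes
\begin{equation}\label{eq:zeta}
\dbar u=\nu+\zeta,\qquad\zeta=-Q(u)\ov{\partial u}+O(|u||\nu|),
\end{equation}
where the last term vanishes on the necks. Below, $c$ denotes constants which are uniform along the sequence. We drop the index $i$ when working on one neck.

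\subsection{Decay estimates}

\begin{lemma}\label{lem:decay}
We have $|\nu|\le c\rho$, and $|u|+|du|\le c\rho$ on $C'=C\setminus\bigcup_i\{|y_i|<1/4\}$. On each neck, where $|x|\le1/2$ and $|y|\le1$, we have
\begin{gather}
|\zeta|\le c\big(|x|^{3/2}+\rho|x|^{3/4}+\rho^2|y|^{3/4}\big),\label{eq:zbound}\\
|u-\tilde vx|\le c\big(\rho+|x|^{3/2}\big),\label{eq:ubound}
\end{gather}
where $\tilde v\in\C^n$ converges to $v_i$.
\end{lemma}

\begin{proof}
Let $M=|\nu|+\sup_{C'}(|u|+|du|)$, so that $M\to0$. There are three steps.

\emph{Step 1.} Write $x=\exp(\sigma+i\tau)$ and $\xi=\partial_\tau u$. Let $G(\sigma)=\|\xi\|^2$, where the norm is the $L^2$ norm on the circle. We have $\partial_\sigma\xi=-\partial_\tau(J\xi)$. Also $\|\xi\|\le\|\partial_\tau\xi\|$, because $\xi$ has mean zero. Since $J(u)-i$ is $C^1$-small on the neck,
\[
G''=2\|\partial_\sigma\xi\|^2+2\langle\partial_\tau\xi,\partial_\sigma(J\xi)\rangle\ge3\|\partial_\tau\xi\|^2\ge\tfrac94G.
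\]
The maximum principle and interior estimates give $|du|\le c(|x|^{3/4}+M|y|^{3/4})$ for $|x|,|y|\le1$. Integrating from $|y|=1$ gives $|u|\le c(M+|x|^{3/4})$. Hence
\begin{equation}\label{eq:zM}
|\zeta|\le c\big(|x|^{3/2}+M|x|^{3/4}+M^2|y|^{3/4}\big).
\end{equation}

\emph{Step 2.} If $\gamma\notin\mathbb Z$, then a $(0,1)$-form on the cylinder $\C^*$ which is bounded by $|x|^\gamma$ is $\dbar$ of a function bounded by $c_\gamma|x|^\gamma$. To see this, divide by $x^{\lceil\gamma\rceil}$, apply the Cauchy transform, and multiply back. Split $\zeta$ into three parts according to \eqref{eq:zM}, extend them by zero, and take $\gamma=3/2,\,3/4,\,-3/4$. We obtain $\phi$ with $\dbar\phi=\zeta$ on the neck, bounded by a multiple of the right side of \eqref{eq:zM}. Laurent expansion then gives
\[
u=H^+(x)+H^-(y)+\phi,
\]
where $H^\pm$ are holomorphic on the unit disc and $H^+(0)=0$. By Cauchy's formula on $|x|=1$, we have $H^+=\tilde vx+O(|x|^2)$ for $|x|\le1/2$, with $|\tilde v|\le c$.

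\emph{Step 3.} Let $\chi$ be a cutoff function equal to $1$ for $|y|\le1/2$ and $0$ for $|y|\ge3/4$. The function
\[
\hat u=u-\sum_i\chi(y_i)(H_i^++\phi_i)
\]
equals $H_i^-$ for $|y_i|\le1/2$, so it extends over the closed surface $C$. It satisfies $\hat u(p_*)=0$ and
\[
|\dbar\hat u-\nu|\le c(\rho+M\rho^{3/4}+M^2).
\]
The operator $(\hat u,\nu)\mapsto(\dbar\hat u-\nu,\hat u(p_*))$ is invertible on $W^{1,4}\oplus E$, uniformly in $m$. So $|\nu|+\sup|\hat u|$ obeys a bound of the same form. By interior estimates for \eqref{eq:zeta}, so does $M$. Therefore $M\le c\rho$ and $|\hat u|\le c\rho$, which gives \eqref{eq:zbound} and \eqref{eq:ubound}. Comparing the limit of \eqref{eq:ubound} with \eqref{eq:taylor} shows that $\tilde v\to v_i$.
\end{proof}

\subsection{Proof of the asymptotic formula}

Fix a small $\delta>0$, and let $C_\delta=C\setminus\bigcup_i\{|y_i|<|t_i|/\delta\}$. This is the part of the domain which contains the ghost and is bounded by the circles $|x_i|=\delta$. On these circles, for $\alpha=\alpha_l$,
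\[
\alpha=-\big(\alpha(p_i)t_ix_i^{-2}+\alpha'(p_i)t_i^2x_i^{-3}+O_\delta(\rho^3)\big)dx_i.
\]
Applying Stokes' theorem to $u\alpha$ gives
\begin{equation}\label{eq:stokes}
\s(\alpha)=\sum_i\big(t_i\alpha(p_i)v_i^\delta+t_i^2\alpha'(p_i)w_i^\delta\big)+\frac1{2\pi i}\int_{C_\delta}\zeta\wedge\alpha+O_\delta(\rho^3).
\end{equation}
Here $v_i^\delta$ and $w_i^\delta$ are the averages of $u/x_i$ and $u/x_i^2$ over $|x_i|=\delta$. By \eqref{eq:taylor}, their limits are $v_i+O(\delta^2)$ and $w_i+O(\delta)$.

\emph{Proof of (a).} On a neck we have $|\alpha|\le c|y|$ and $|xy|\le\rho$. On $C'$ we have $|\zeta|\le c\rho^2$. So by \eqref{eq:zbound}, the integral in \eqref{eq:stokes} is at most $c(\rho\delta^{1/2}+\rho^{7/4})$. Divide by $\rho$, pass to the limit, and let $\delta\to0$.

\emph{Proof of (b).} Now every $|t_i|$ is comparable to $\rho$. Fix a large $\Lambda$, and cut $C_\delta$ along the circles $|y_i|=1/\Lambda$.

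First consider the part where all $|y_i|\ge1/\Lambda$. By Lemma~\ref{lem:decay}, the maps $u/\eps$ are locally bounded on $C\setminus\{p_i\}$. Since $\nu=o(\rho)$, they subconverge in $C^1_{\rm loc}$ to a holomorphic map. By \eqref{eq:ubound}, this map has principal parts $\mu_iv_i/y_i$. So it is the map $f$ in \eqref{eq:Theta}, normalized by $f(p_*)=0$. By \eqref{eq:N} and \eqref{eq:zeta},
\[
\ov\eps^{\,-2}\zeta\longrightarrow-N(\ov f,d\ov f)
\]
uniformly on this part.

Next consider the rest of a neck, where $c^{-1}\Lambda\rho\le|x|\le\delta$. By \eqref{eq:ubound} and interior estimates, $|u|+|du|\le c|x|$. Put $u'=u-\tilde vx$. Then $|\dbar u'|\le c|x|^2$. So on each subcylinder of unit length, $\partial u'$ obeys the bound \eqref{eq:ubound} in $L^2$. Because $N$ is skew,
\[
N(\ov u,\ov{\partial u})=N(\ov{u'},\ov{\partial u})+N(\ov{\tilde vx},\ov{\partial u'}).
\]
Hence the $L^2$ norm of $\zeta$ on such a subcylinder is at most $c(\rho|x|+|x|^{5/2})$. Also $|\alpha_0|\le c(|b|\rho/|x|+\rho^2/|x|^2)$. Summing over subcylinders, this region contributes at most
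\[
c\rho|b|\big(\rho|\log\rho|+\delta^{3/2}\big)+c\rho^2\big(\Lambda^{-1}+\delta^{1/2}\big).
\]
Now put $\alpha=\alpha_0$ in \eqref{eq:stokes}, subtract the claimed expansion, and divide by $\rho|b|+\rho^2$. Pass to the limit, and then let $\Lambda\to\infty$ and $\delta\to0$. This proves Proposition~\ref{prop:asym}.\qed

\section{Deforming to the leading section}\label{sec:deform}

\subsection{The leading section $\s_0$}

Let $\mc B_J$ be the manifold of tuples $\lambda=(\theta,\mu,\beta,m,\mathbf u)$, where $\theta\in\R/2\pi\mathbb Z$, $\mu\in(\C^*)^r$ with $\mu_1=1$, $\beta=(\beta_i)_{i>e}\in\C^e$, $m\in\mc C_0$, and $\mathbf u\in\mc Y_J$. Such a tuple has an underlying stable map $(m,\mathbf u)$. For small $\rho>0$, it also determines gluing parameters
\begin{equation}\label{eq:blowup}
\eps=\rho\exp(i\theta),\qquad t=\eps\mu,\qquad b=\eps\beta.
\end{equation}
From now on $\rho$ stands for $|t_1|$. Define $\s_0:\mc B_J\to(\C^n)^h$ by
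\[
\s_0=\Big(\sum_{i>e}\beta_i\mu_iv_i+\sum_{i=1}^ra_i\mu_i^2w_i+\exp(-4i\theta)\Theta,\ \ \Big(\sum_{i=1}^r\mu_i\alpha_l(p_i)v_i\Big)_{l=1}^e\Big).
\]
By (G2) we can vary $w_1,v_1,\dots,v_e$ freely, so $\s_0$ is a submersion. Thus $\mc Z_J=\s_0^{-1}(0)$ is a manifold of dimension $d-1$. Note that $\s_0$ is invariant under the rotation $\theta\mapsto\theta+\pi/2$.

\begin{definition}
A point of $\mc Z_J$ is \emph{resonant} if $v_1,\dots,v_e,\Theta$ are linearly independent over $\C$.
\end{definition}

This is an open condition, and the set of $J$ which admit a resonant point is open. At a resonant point, Lemma~\ref{lem:noether} shows that the underlying stable map determines $\mu$, and then $\beta$ and $\exp(-4i\theta)$.

\begin{lemma}\label{lem:imm}
The map $(\mathrm{domain},\ev)$ is an immersion on $\mc Z_J$ at every resonant point.
\end{lemma}

\begin{proof}
A vector in the kernel has $\dot m=\dot s=0$, and $\dot u\in\ker D$ vanishes at the marked points. By (G3), $\dot u$ is tangent to the curve. So it is a holomorphic vector field with at least three zeroes on each component, and hence zero. Lemma~\ref{lem:noether} gives $\dot\mu=0$. Finally $\sum\dot\beta_i\mu_iv_i=4i\dot\theta\exp(-4i\theta)\Theta$, which forces $\dot\beta=0$ and $\dot\theta=0$.
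\end{proof}

\subsection{Limits of smooth curves}

Fix a resonant point $\lambda_1\in\mc Z_{J_1}$, with underlying stable map $u_1$ and $o=u_1(C)$. Consider the map on $\Sigma_{m,s,t}$ which equals $u_1$ on $S\setminus\bigcup_i\{|x_i|<|t_i|^{1/2}\}$ and equals $o$ elsewhere. Let $\mc N$ be the set of maps within a small closed $C^0$ distance of it, with $(m,s,t)$ in a small closed ball about the domain of $u_1$. The definition of $\mc N$ does not involve $J$. Among holomorphic stable maps, such sets form a basis of closed Gromov neighborhoods of $u_1$.

\begin{lemma}\label{lem:limits}
If $\mc N$ and the neighborhood $U$ of $J_1$ are sufficiently small, then:
\begin{description}
\item{(a)} For $J\in U$, every smooth $J$-holomorphic curve in $\mc N$ is simple, and has $t/t_1$ as close as desired to the $\mu$ component of $\lambda_1$.
\item{(b)} Take a sequence of such curves with $t_1\to0$, whose almost complex structures converge to $J\in U$. Along a subsequence, the curves and the quantities $(\arg t_1,t/t_1,b/t_1)$ converge, and the limits define a point of $\mc Z_J$. This point is as close as desired to one of the four rotations of $\lambda_1$.
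\end{description}
\end{lemma}

\begin{proof}
Simplicity follows from (G1). If smooth curves converge to $u_1$, then by Proposition~\ref{prop:asym}(a), every limit of $t/\max|t_i|$ solves \eqref{eq:first}. So Lemma~\ref{lem:noether} gives (a).

In (b), part (a) shows that $t\to0$. So a subsequence converges to a point of $\mc C\times\mc Y_J$, with $t/t_1\to\mu\in(\C^*)^r$. The vectors $v_{e+1},\dots,v_r$ of the limit are independent. Hence Proposition~\ref{prop:asym}(a) for $l=0$ gives $b\to0$. Then Proposition~\ref{prop:asym}(b) shows that $b/t_1$ is bounded, and that every limit is a zero of $\s_0$. The last claim holds because near a resonant point, $\beta$ and $\exp(-4i\theta)$ are determined continuously by $(\mu,m,\mathbf u)$.
\end{proof}

\subsection{Counting ends}\label{sec:ends}

Let $\Psi$ be either of the two maps from the introduction, and assume that it is an immersion on $\mc Z_{J_1}$ at $\lambda_1$. Choose a smooth map $F'$ from a neighborhood of $\Psi(u_1)$ in $P$ to $\R^{d-1}$, such that $F'\circ\Psi$ is a chart for $\mc Z_{J_1}$ centered at $\lambda_1$. For $J$ near $J_1$, let $\lambda_J\in\mc Z_J$ be the nearby zero of $F'\circ\Psi$, and let $u_J$ be its underlying stable map. Define
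\[
G=(F'\circ\Psi,|t_1|):\mc N\to\R^d,\qquad L_J^\rho=G^{-1}(0,\rho)\cap\mc M^*_{g,k}(A;J).
\]

\begin{proposition}\label{prop:ends}
For sufficiently small $\mc N$, there are $\rho_0>0$ and a neighborhood $U$ of $J_1$ such that the following hold for $J\in U$ and $0<\rho\le\rho_0$.
\begin{description}
\item{(a)} $L_J^\rho$ is a compact subset of the interior of $\mc N$, and converges to $u_J$ as $\rho\to0$.
\item{(b)} If $J$ is regular, then the restriction of $G$ to $\mc M^*_{g,k}(A;J)\cap\operatorname{int}\mc N$ has degree $\pm4$ over $(0,\rho)$. The sign is independent of $J$ and $\rho$.
\end{description}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:limits}(b), every limit of elements of $L^\rho_J$ with $\rho\to0$ comes from a rotation of $\lambda_J$, and so equals $u_J$. This also holds when $J$ varies along the sequence, which proves (a). Taking $U$ path connected, the usual cobordism argument shows that the degree in (b) is independent of $J$ and $\rho$. We compute it for fixed $J$ and small $\rho$.

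Let $\Omega\subset\mc B_J$ be the product of the $\theta$ circle with a small closed ball about the other components of $\lambda_J$. By \eqref{eq:blowup} and Proposition~\ref{prop:glue}, $\Omega$ is identified with a domain in the hypersurface $|t_1|=\rho$ of $\mc T_J$. By Lemma~\ref{lem:limits}(b), this domain contains $L_J^\rho$ in its interior when $\rho$ is small. So up to sign, we need the degree over $0$ of the map
\[
\Phi_\rho=\big(\eps^{-2}\s(\alpha_0),\,\eps^{-1}\s(\alpha_1),\dots,\eps^{-1}\s(\alpha_e),\,F'\circ\Psi\big)
\]
on $\Omega$. Let $\Phi_0=(\s_0,F'\circ\Psi)$.

We claim that for small $\rho$, no convex combination of $\Phi_\rho$ and $\Phi_0$ vanishes on $\partial\Omega$. Otherwise there are such zeroes with $\rho\to0$, converging to some $\lambda\in\partial\Omega$. By Proposition~\ref{prop:asym}(a), all components of $\Phi_\rho$ except the first converge to those of $\Phi_0(\lambda)$, which therefore vanish. Since $b=O(\rho)$, it follows that $\s=o(\rho)$. Now Proposition~\ref{prop:asym}(b) shows that the first component also converges. Hence $\Phi_0(\lambda)=0$. But the only zeroes of $\Phi_0$ in $\Omega$ are the four rotations of $\lambda_J$, which are interior points. This proves the claim.

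These four zeroes are nondegenerate. They have the same sign, because the rotation preserves both $\Phi_0$ and the orientation of $\Omega$. So the degree is $\pm4$.
\end{proof}

\section{Existence of resonant points}\label{sec:exist}

\subsection{Choosing the ghost}

The Wahl map $\Lambda^2H^0(K_C)\to H^0(K_C^3)$ sends
\[
\alpha_l\wedge\alpha_{l'}\longmapsto\alpha_0^2\,(f_l\,df_{l'}-f_{l'}\,df_l),\qquad\text{where } f_0=1.
\]
Ciliberto, Harris and Miranda \cite{chm} proved that it is surjective for a general curve of genus $12$. For $1\le l<l'\le e$, define
\[
\kappa_{ll'}=\int_C\ov{(f_l\,df_{l'}-f_{l'}\,df_l)}\wedge\alpha_0.
\]

\begin{lemma}\label{lem:kappa}
For $h=3$, there is a pair $(C,\alpha_0)$ such that $(C,p)$ has no automorphisms and some $\kappa_{ll'}$ is nonzero. For $h=12$, this holds for a general curve $C$ and any $\alpha_0$ with simple zeroes.
\end{lemma}

\begin{proof}
Suppose that $\alpha_0^3$ is in the image of the Wahl map. Then $\alpha_0$ is a linear combination of the forms $df_l$ and $f_l\,df_{l'}-f_{l'}\,df_l$. Since $\int d\ov f_l\wedge\alpha_0=0$ and $\int\ov\alpha_0\wedge\alpha_0\ne0$, some $\kappa_{ll'}$ is nonzero. This settles $h=12$.

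On the quartic $Z_1^4+Z_2^4=1$, the form $\alpha_0=dZ_1/Z_2^3$ has simple zeroes at infinity and equals $Z_2\,dZ_1-Z_1\,dZ_2$. So $\kappa_{12}\ne0$. This persists for a nearby quartic without automorphisms.
\end{proof}

\subsection{Choosing the other components}

Fix $h\in\{3,12\}$ and $(C,\alpha_0)$ as in Lemma~\ref{lem:kappa}. Regard $\C^e$ as $\C^e\times0\subset\C^n$.

\begin{lemma}\label{lem:good}
Suppose that $(A,g)$ is $h$-ample and $k$ is large. Then there are a compatible $J_0$, standard in a Darboux chart about a point $o$, and a good $J_0$-holomorphic map $u_0$ in the class $A$, with $u_0(q_i)=o$, $v_i=c_i$ and $w_i=0$. The nodal curve $C\cup S$ has genus $g$.

On $\CP^n$ in large degree, the same holds with $J_0$ the standard complex structure, using an affine chart.
\end{lemma}

\begin{proof}
Take $S$ from the definition of $h$-ample, and place $r_a$ of the points $q_i$ on $S_a$. Homotope the map so that it equals $c_ix_i$ on a small disc about each $q_i$. We use Gromov's relative $h$-principle for symplectic immersions \cite[\S3.4.2]{gromov}, \cite[\S16.4]{em}. For surfaces, it says that a map with positive area on each component is homotopic, relative to discs of small area on which it is symplectic, to a symplectic immersion. Since $2n\ge6$, a small perturbation away from the $q_i$ achieves (G1). Call the result $u_0$. Choose a compatible $J_0$, standard near $o$, which preserves its tangent planes.

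Near $q_i$ the operator $D$ equals $\dbar$. So it induces an operator $D'$ on $u_0^*TX\otimes\mc O(-3\sum q_i)$, and (G2) holds if $D'$ is surjective. The index of $D'$ on $S_a$ is
\[
2\big(c_1(A_a)-3nr_a+n(1-g_a)\big)\ge0.
\]
Choose $J_0$ so that the cokernel of $D'$ has the least possible dimension. Suppose that on some component there is a cokernel element $\eta\ne0$. Then on that component there is also a kernel element $\xi\ne0$. It is not everywhere tangent to the curve, because a holomorphic vector field with a triple zero vanishes. By unique continuation, there is a point away from the $q_i$ where $\eta$ and the normal part of $\xi$ are both nonzero.

A variation $Y$ of $J_0$ which vanishes along the curve changes $D'\xi$ by $\frac12(\nabla_\xi Y)\,du_0\circ j$. We can choose $Y$, supported near the image of that point, so that this pairs nontrivially with $\eta$. A small perturbation in the direction $Y$ then lowers the dimension of the cokernel, which is a contradiction. So (G2) holds.

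On $\CP^n$, take $r_a=1$ for all $a$, and let all but one of the $S_a$ be spheres. Define $u_0$ by sections of line bundles of large degree which have the prescribed $2$-jets at the $q_i$ and are otherwise generic. Then $u_0$ is an immersion satisfying (G1), because $n\ge3$. The Euler sequence shows that $D'$ is surjective.

In both cases, sufficiently many generic marked points give (G3) and the conditions in \S2.1(ii).
\end{proof}

\begin{proposition}\label{prop:exist}
For all $J$ in an open dense subset of a neighborhood of $J_0$, there is a resonant point whose ghost is $(C,p)$. In the Darboux chart case, one such structure is a tame $J_1$ for which the projection $\pi:\C^n\to\C^e$ is holomorphic on a closed ball $B$ about $o$.
\end{proposition}

\begin{proof}
Take $\theta=0$, $\beta=0$, $\mu=(1,\dots,1)$ and $v_i=c_i$. Then \eqref{eq:first} holds with $f=f^{\rm can}$. In terms of the standard basis $\mathbf e_l$,
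\[
\Theta=-\frac1{2\pi i}\sum_{l<l'}\kappa_{ll'}N(\mathbf e_l,\mathbf e_{l'}).
\]
This is an analytic function of the $1$-jet of $J$ at $o$, and it vanishes at $J_0$. For $J$ near $J_0$, condition (G2) provides $\mathbf u\in\mc Y_J$ with
\[
u(q_i)=o,\qquad v_i=c_i,\qquad a_1w_1=-\Theta,\qquad w_2=\cdots=w_r=0.
\]
This gives a point of $\mc Z_J$, which is resonant if $\Theta\notin\C^e$. By analyticity, it is enough to achieve this for one $1$-jet.

After relabeling, $\kappa_{12}\ne0$. Let $Q(Z)$ have last row $\tau(-\ov Z_2,\ov Z_1,0,\dots,0)$, with $\tau\neq0$ small, and all other rows zero. Then $\Theta$ is a nonzero multiple of $\mathbf e_n$. Cutting off $Q$ away from $o$ gives $J_1$. In the compatible case use $Q+Q^T$ instead. Symmetric matrices correspond to structures compatible with the standard symplectic form, and in either chart $\omega$ is standard to first order at $o$. Adding $Q^T$ does not change $N$ on $\C^e\times\C^e$.
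\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}

Let $J$ be regular and in the open set of Proposition~\ref{prop:exist}, with $h=3$ and $k$ large. Apply \S\ref{sec:ends} to the resonant point, using Lemma~\ref{lem:imm}. Let $O=\ov{\mc M}{}^*_{g,k}(A;J)\cap\operatorname{int}\mc N$, and let $I=\{0\}\times[-1,\rho_0]\subset\R^d$. By Lemma~\ref{lem:limits} and Proposition~\ref{prop:ends},
\[
O\cap G^{-1}(I)=\{u_J\}\cup\bigcup_{0<\rho\le\rho_0}L_J^\rho
\]
is compact. So after shrinking $O$, the map $G$ is a proper map to a connected open neighborhood $I'$ of $I$.

A fundamental class would define a functional on $H^d_c(O;\mathbb Q)$. Evaluate it on the pullback of the generator of $H_c^d(I';\mathbb Q)$. If we represent the generator near $(0,-1)$, we get $0$. If we represent it near $(0,\rho_0)$, we get $\pm4$. This is a contradiction.

The argument applies to arbitrarily small neighborhoods of $u_J$. Near $u_J$, adding a marked point on $S$ multiplies both the moduli space and its closure by a disc. So the conclusion holds for every $k\ge0$.\qed

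\section{Wall crossing}\label{sec:wall}

The ends just found make the local count jump across a wall in $\mc J$. We do not control the other degenerations in the moduli space, so we must show that they cannot cancel this jump. We do so by taking an alternating sum over many perturbations with disjoint supports.

Continue with the notation of \S\ref{sec:ends}. Let $\mc J'$ be $\mc J$ or $\mc J_B$. By a \emph{limit map} we mean a limit of elements of $\mc M^*_{g,k}(A;J)$ as $J\to J_1$ in $\mc J'$.

\begin{proposition}\label{prop:wall}
Suppose that $\Psi$ is an immersion on $\mc Z_{J_1}$ at $\lambda_1$, and that:
\begin{description}
\item{(*)} Every limit map $u'$ whose image contains $u_1(S)$, and which has $\Psi(u')=\Psi(u_1)$, equals $u_1$.
\end{description}
Then every constraint is isotopic to one with no invariant count on $\mc J'$.
\end{proposition}

\begin{proof}
There are four steps.

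\emph{Step 1.} By (G3), the image of $T_{\lambda_1}\mc Z_{J_1}$ under $d\Psi$ contains none of the summands $T_{u_1(z_j)}X$ of $TP$. So there is a function $F''$, vanishing at $\Psi(u_1)$, whose differential annihilates this image but none of these summands. The map $(F',F'')$ is a submersion at $\Psi(u_1)$. Since $P$ is connected, any constraint is isotopic to a constraint $K_0$ which is defined near $\Psi(u_1)$ by $F'=F''=0$. Choose $\mc N$ so small that $\Psi(\mc N)$ lies in this region. Define
\[
W(J)=F''(\Psi(u_J)).
\]
This is a $C^1$ function of $J$ in the $C^l$ topology for large $l$, and $W(J_1)=0$.

\emph{Step 2.} We claim that every open set $O\subset X$ which meets $u_1(S)$ supports a variation $Y$ of $J_1$ with $dW(Y)=1$.

Shrink $O$ so that it avoids $o$ and the images of the marked points, and meets the curve in one component $S_a$. Choose $z_j\in S_a$ and $\xi_0\in T_{u_1(z_j)}X$ with $dF''(\xi_0)=1$. The adjoint of $D$ has unique continuation. So by the Runge theorem of \cite{lax}, solutions of $D\xi=0$ on small discs about the special points of $S_a$ can be approximated by sections $\xi$ with $D\xi$ supported in $u_1^{-1}(O)$. A dense subspace of a finite dimensional space is everything, so finite jets can be matched exactly.

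Thus we can take $\xi(z_j)=\xi_0$, with $\xi$ vanishing at the other marked points and having zero $2$-jet at the $q_i$. Extend $\xi$ by zero to the other components. Choose $Y$ supported in $O$ with $D\xi+\frac12Y\,du_1\circ j=0$, as in \cite[\S3.2]{ms}. Then $(\xi,Y)$ preserves the equation $\s_0=0$ to first order. So it differs from the derivative of $\lambda_J$ by a tangent vector to $\mc Z_{J_1}$. It follows that $dW(Y)=dF''(\xi_0)=1$.

\emph{Step 3.} Let $J\in\mc J'$ be generic and near $J_1$, with $W(J)\ne0$, and suppose that $\#(J,K_0)$ is defined. The set $\bigcup_{\rho\le\rho_0}L_J^\rho$ is an oriented $1$-manifold. For small $\rho$, the function $F''\circ\Psi$ has the sign of $W(J)$ on $L_J^\rho$. Counting its zeroes between $L_J^\rho$ and $L_J^{\rho_0}$, and using Proposition~\ref{prop:ends}, we get
\begin{equation}\label{eq:jump}
\#(J,K_0)=\pm4\cdot\mathbf 1_{W(J)>0}+\mc R(J,K_0),
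\end{equation}
with a fixed sign. Here $\mc R$ is a signed count of two kinds of smooth curves: those in $L_J^{\rho_0}$ with $F''\circ\Psi>0$, and those in $\Psi^{-1}(K_0)$ outside $\mc N\cap\{|t_1|\le\rho_0\}$. All of them lie outside a fixed open neighborhood $\mc N'$ of $u_1$. Apart from holomorphicity, the conditions defining them do not involve $J$.

\emph{Step 4.} The limit maps outside $\mc N'$ form a compact set. By (*), each of them either has $\Psi\ne\Psi(u_1)$, or meets some component of $u_1(S)$ in only finitely many points. So we can choose a small ball $O_0\subset P$ about $\Psi(u_1)$, and disjoint small balls $O_1,\dots,O_l\subset X$ centered on $u_1(S)$, with $l\ge1$ and the following property. For $J\in\mc J'$ near $J_1$, every curve in $\mc M^*_{g,k}(A;J)\setminus\mc N'$ avoids the closure of some $O_a$. For $a=0$, this means that its image under $\Psi$ does so. When $\mc J'=\mc J_B$, we take $O_1,\dots,O_l$ disjoint from $B$.

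For $a\ge1$, let $Y_a$ be the variation supported in $O_a$ given by Step 2. Let $\chi$ be supported in $O_0$ and equal to $1$ near $\Psi(u_1)$. For small $\tau>0$, replacing $F''$ by $F''+\tau\chi$ defines a constraint $K_1$ isotopic to $K_0$. Formula \eqref{eq:jump} holds for $K_1$, with $W+\tau$ in place of $W$.

Use the pointwise chart $Y\mapsto J(Y)=J_1\exp(-J_1Y)$. For $I\subset\{0,\dots,l\}$, put
\[
J_I=J\Big(Y+\tau\sum_{a\in I\setminus\{0\}}Y_a\Big).
\]
Let $K_I$ be $K_1$ if $0\in I$, and $K_0$ otherwise. When $Y=-(l+\frac12)\tau Y_1$, the function whose sign enters \eqref{eq:jump} for $(J_I,K_I)$ equals
\[
\big(|I|-l-\tfrac12\big)\tau+o(\tau).
\]
For small $\tau$, this is positive when $I=\{0,\dots,l\}$ and negative otherwise. The same holds for nearby $Y$.

Suppose that both $K_0$ and $K_1$ have invariant counts on $\mc J'$. By Baire's theorem, we can choose such a $Y$ so that every $J_I$ is generic and lies in both residual sets. Since $l\ge1$, invariance gives
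\[
\sum_I(-1)^{|I|}\#(J_I,K_I)=0.
\]
On the other hand, consider a curve counted by $\mc R(J_I,K_I)$, and let $a$ be the first index for which it avoids $\ov O_a$. The same curve is counted, with the same sign, when $a$ is added to or removed from $I$. So the terms $\mc R$ cancel in pairs. By \eqref{eq:jump} the alternating sum is $\pm4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
By Proposition~\ref{prop:exist} and Lemma~\ref{lem:imm}, we need only check (*) for $\Psi=(\mathrm{domain},\ev)$. Let $u'$ be as in (*). Since $u'$ and $u_1$ have the same area, the nonconstant components of $u'$ correspond bijectively to the curves $u_1(S_a)$, and map onto them with degree one. In particular there are at most $r$ of them.

The domain of $u'$ stabilizes to $C\cup S$. A marked point which does not lie on this copy of $S$ lies on its own contracted tree, and that tree contains a nonconstant component. So at least two marked points remain on each $S_a$. They have distinct images, so $u'$ is nonconstant on each $S_a$. This accounts for all the nonconstant components. Hence $u'$ is constant on $C$, and by stability there are no further components. Finally, $u'|_S$ differs from $u_1|_S$ by an automorphism which fixes the marked points. Thus $u'=u_1$.
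\end{proof}

\section{Rigid ghosts}\label{sec:rigid}

To prove Theorem~\ref{thm:primary}, we need a ghost which is determined by the tangent lines of the branches. Let $C\subset\CP^e$ be a general canonical curve of genus $h=12$, with normal bundle $N_C$. Let $\Gamma\subset\C^e$ be the union of the lines $\C c_i$, with ideal $I_\Gamma$ and coordinate ring $R_\Gamma$.

\subsection{Curves asymptotic to the cone}

We use two known results, in addition to the surjectivity of the Wahl map.
\begin{itemize}
\item The dimension of $H^0(N_C(-1))$ is $h$ plus the corank of the Wahl map \cite{wahl1}. So for our curve this space is spanned by the translations and the dilation of $\C^e$.
\item A canonical curve of genus at least $11$ and Clifford index at least $3$ has $H^1(\CP^e,\mc I_C^2(j))=0$ for all $j\ge3$ \cite{abs}.
\end{itemize}
The next lemma applies these in the manner of Pinkham \cite{pinkham} and Wahl \cite{wahl2}.

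\begin{lemma}\label{lem:unique}
Suppose that a subscheme of $\C^e$ has $I_\Gamma$ as its ideal of top degree forms. Then it is a translate of $\Gamma$, or a translate of a nonzero multiple of $f^{\rm can}(C\setminus\{p_i\})$.
\end{lemma}

\begin{proof}
First, $H^0(N_C(-2))=0$. Otherwise the multiples of one section by linear forms would span $H^0(N_C(-1))$, whereas this bundle is globally generated of rank $10$.

Let $R$ be the canonical ring and $I$ the homogeneous ideal of $C$. Then $R$ is Gorenstein of dimension two with canonical module $R(1)$, and $R_\Gamma=R/\alpha_0R$. We have $\Hom(I/I^2,R)_j=H^0(N_C(j))$. By local duality and projective normality,
\[
\big(\operatorname{Ext}^1_R(I/I^2,R)_j\big)^*\simeq H^1_{\mathfrak m}(I/I^2)_{1-j}\simeq H^1(\CP^e,\mc I_C^2(1-j)),
\]
which vanishes for $j\le-2$. So the sequence $0\to R(-1)\to R\to R_\Gamma\to0$ gives
\[
\Hom(I_\Gamma,R_\Gamma)_{-1}\simeq H^0(N_C(-1)),\qquad\Hom(I_\Gamma,R_\Gamma)_j=0\quad(j\le-2).
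\]

If two ideals as in the statement first differ in the terms $j$ degrees below the top, then their difference is a nonzero element of $\Hom(I_\Gamma,R_\Gamma)_{-j}$. Hence such an ideal is determined by its class in $\Hom(I_\Gamma,R_\Gamma)_{-1}$. The ideals $\{F(\tau,Z-Z_0)\mid F\in I\}$, with $(\tau,Z_0)\in\C\times\C^e$, realize every class. These define the subschemes listed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:primary}(a)}

We claim that $\ev$ is an immersion on $\mc Z_J$ at the resonant points of Proposition~\ref{prop:exist}. Consider a vector in the kernel. By (G3), $\dot u=du(\xi)$ for a vector field $\xi$ on $S$ which vanishes at the marked points. The vectors $\dot u(q_i)$ are all equal and lie in the distinct lines $\C v_i$, so $\xi(q_i)=0$. Thus the deformation of $(S,q,z)$ is trivial, which means that $\dot s=0$. As in Lemma~\ref{lem:imm}, it follows that $\dot u=0$.

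Along a path in $\mc Z_J$ with this tangent vector, the maps $\pi\circ f$ are canonical embeddings of the ghosts. Their points at infinity $[\pi v_i]$ are fixed to first order. So the normal variation lies in $H^0(N_C(-1))$, and comes from a translation and a dilation. Hence $\dot m=0$, and Lemma~\ref{lem:imm} proves the claim.

All nearby points of $\mc Z_J$ are resonant. By Proposition~\ref{prop:ends}, their underlying stable maps are limits of simple smooth curves. So the limit set of $\ev$ contains a $(d-1)$-dimensional submanifold. This cannot be covered by the smooth image of a manifold of dimension $d-2$.\qed

\subsection{Proof of Theorem~\ref{thm:primary}(b)}

Take $J_1$ and $B$ from Proposition~\ref{prop:exist}. By Proposition~\ref{prop:wall} and the claim just proved, it remains to verify (*) for $\Psi=\ev$ and $\mc J'=\mc J_B$. Let $u'$ be a limit map as in (*), and consider smooth curves converging to it. By equality of areas, they converge to $u_1(S)$ with multiplicity one. Their mean curvatures are uniformly bounded, so by Allard's theorem \cite{allard} they are graphs over $u_1(S)$ outside any given neighborhood of $o$. We analyze them near $o$ in three steps.

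\emph{Step 1.} Change linear coordinates on $\C^e$ so that $Z_1(c_i)\ne0$ for all $i$. Then $R_\Gamma$ is a free $\C[Z_1]$-module. It has a basis of monomials $P_1,\dots,P_r$ in $Z_2,\dots,Z_e$, and the numbers of these in degrees $0,1,2,3$ are $1,e-1,e-1,1$. So their degrees sum to $3e$.

Let $\Sigma'$ be the part of a curve in the sequence which lies near $o$, over a small fixed disc in the $Z_1$ plane. Since $J\in\mc J_B$, the functions $Z_1,\dots,Z_e$ are holomorphic on $\Sigma'$. The total genus is $g$, so $\chi(\Sigma')=2-2h-r$. Thus $Z_1$ is a degree $r$ cover of the disc with $r-\chi(\Sigma')=6e$ ramification points, counted with multiplicity.

Evaluate $P_1,\dots,P_r$ at the $r$ points of a fiber, and square the determinant. This gives a holomorphic function on the disc. It is the discriminant of the cover, times the square of the determinant of the $P_j$ with respect to a basis of $(Z_1)_*\mc O_{\Sigma'}$. For the limit curve, it has a single zero, of order $6e$. So far along the sequence it has exactly $6e$ zeroes, all of which come from the discriminant. Therefore the $P_j$ form a basis of $(Z_1)_*\mc O_{\Sigma'}$. In particular $\pi$ embeds $\Sigma'$.

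\emph{Step 2.} For each monomial $M$ in $Z_2,\dots,Z_e$ of degree $2$, $3$ or $4$, we now have a unique relation
\begin{equation}\label{eq:table}
M=\sum_j\Big(\sum_{i\ge0}\gamma_{M,j,i}Z_1^i\Big)P_j
\end{equation}
on $\Sigma'$. These relations generate the ideal of $\pi(\Sigma')$. By Cramer's rule and the maximum principle, the power series in \eqref{eq:table} converge uniformly along the sequence. Call $\deg M-\deg P_j-i$ the \emph{weight} of $\gamma_{M,j,i}$. Cramer's rule also shows that for the limit curve, the coefficients of positive weight vanish, while those of weight zero are the coefficients for $\Gamma$.

Define the \emph{size} to be the maximum of $|\gamma|^{1/\text{weight}}$ over the coefficients of positive weight. We can do the same after translating the coordinates to any center in a small closed ball. If the size is zero at some center, then all the relations vanish to second order there, so the curve is singular at that point. Thus for $\Sigma'$ the size is positive at every center, while for the limit curve it vanishes only at the origin.

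For each curve in the sequence, choose a center which minimizes the size, and let $\delta>0$ be the minimum. The centers tend to the origin, and $\delta\to0$. Dilate by $\delta^{-1}$ about the chosen center. The coefficients of positive weight are then bounded by $1$, those of weight zero converge to the coefficients for $\Gamma$, and the remaining terms tend to zero on compact sets. So a subsequence of the multiplication tables \eqref{eq:table} converges.

The limit is a filtered algebra, free over $\C[Z_1]$ with basis $P_j$, whose associated graded algebra is $R_\Gamma$. By minimality, its size is at least $1$ at every center in $\C^e$. So it does not define a translate of $\Gamma$. By Lemma~\ref{lem:unique}, it defines a translated and dilated copy of the smooth affine curve $C\setminus\{p_i\}$.

\emph{Step 3.} The dilated curves therefore converge smoothly on compact sets to this copy of $C\setminus\{p_i\}$. The function $Z_1$ has $6e$ ramification points on it. So the rest of $\Sigma'$ consists of $r$ unramified annuli, whose moduli tend to infinity. On each annulus, the mean of the holomorphic map $Z/Z_1$ over a circle is independent of the circle. Hence the annulus which starts at $p_i$ ends on the branch through $q_i$.

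Thus $u'=u_1$ after forgetting the marked points. Since $\ev(u')=\ev(u_1)$, condition (G1) shows that the marked points agree too. This proves (*), and with it the theorem.\qed

\end{document}
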